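\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{df}[thm]{Definition}
\newtheorem*{tthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\pr}[2]{\langle #1,#2^\vee\rangle}
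\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ord}{ord}

\title{Secants of minimal orbits are defined in degree at most five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the secant variety of the minimal orbit in an arbitrary irreducible representation of a complex semisimple group. We prove that it is projectively normal and that its ideal is generated in degree at most five, whatever the group and the highest weight. For minuscule and cominuscule varieties, cubics and quartics suffice, and this is sharp for the spinor varieties. We also compute the character of the homogeneous coordinate ring.
\end{abstract}
\maketitle

\section{Introduction}
This article is about the equations of the secant variety $\sigma(X)$ of the minimal orbit $X=G/P\subset\PP(V)$ in an irreducible representation $V$ of a complex semisimple group $G$. The model example is the variety of matrices of rank one. Its ideal is generated by the $2\times2$ minors, and the ideal of its secant variety by the $3\times3$ minors.

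By a theorem of Kostant, the first statement is universal: the ideal of every minimal orbit is generated by quadrics. Landsberg and Manivel asked whether, likewise, the ideal of $\sigma(X)$ is always generated by cubics \cite[Section 3]{LM}. It is not, since the secant of the spinor variety of type $D_7$ is defined by quartics and lies on no cubic \cite{LW09,Man}. We show that Kostant's theorem nevertheless has an analogue for secant varieties.

\begin{tthm}[Theorems \ref{thm:equations} and \ref{thm:normal}]
Let $X\subset\PP(V)$ be the minimal orbit in any irreducible representation of any complex semisimple group. Then $\sigma(X)$ is projectively normal, and its homogeneous ideal is generated in degree at most five. If $H^0(X,\Omega^1_X(1))=0$, the ideal is generated in degree at most four.
\end{tthm}

The generators are obtained from the quadrics containing $X$ by linear algebra. The proof also gives the character of the coordinate ring of $\sigma(X)$ in every degree.

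\begin{cor}\label{cor:intro}
The ideal of $\sigma(X)$ is generated by cubics and quartics when $X$ is:
\begin{itemize}
\item a minuscule or cominuscule variety in its minimal embedding, such as a Grassmannian, a Lagrangian Grassmannian or a spinor variety,
\item a symplectic Grassmannian in its Pl\"ucker embedding,
\item a Segre product of any number of these.
\end{itemize}
For the spinor variety of type $D_n$, quartics are needed for every $n\geq7$.
\end{cor}

Our method is to degenerate pairs of points of the cone $\hat X$ to tangent vectors. The ideal of $\sigma(X)$ then appears as a quotient of a module of syzygies attached to the ring $\cT$ of functions on the tangent bundle of $\hat X$. We control these syzygies in two steps. First we determine the shape of the resolution of $\cT$ over the coordinate ring of $X$, using filtrations by Schubert modules in the sense of Polo \cite{Polo} and the argument of Inamdar--Mehta and Bezrukavnikov for the Koszul property \cite{IM,Bez}. Then we turn Kostant's Casimir identity into a homotopy on a Koszul complex. The description of a secant variety through the ideal of the diagonal goes back to Simis and Ulrich \cite{SU}. The first of the vanishing statements we meet is the surjectivity of the Gaussian map, which is a theorem of Kumar \cite{Kum}.

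The ideal of $\sigma(X)$ is known for Segre--Veronese varieties \cite{Rai} and for Hermitian symmetric spaces of rank at most three \cite{LW09}. For varieties that are both minuscule and cominuscule, Manivel and Micha\l ek \cite{MM} identified the local equations of $\sigma(X)$ with relations among generalized determinants, and for Grassmannians they determined the cubic equations. The orbits and singular loci in the cominuscule case are studied in \cite{Gal}.

Degree bounds have been obtained in several families by Noetherianity arguments. Sam \cite{Sam} treated the embeddings of a fixed flag variety, and Laudone \cite{Lau} the Pl\"ucker embeddings of all Grassmannians, following the set-theoretic result of \cite{DE}. These theorems cover higher secant varieties too, but their bounds are not explicit. In another direction, projective normality and generation by cubics hold for any smooth variety under a positivity assumption that grows with the dimension \cite{CLPS,CP}. To our knowledge, no bound on the generators that is uniform over all minimal orbits was available.

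The optimal uniform bound is thus four or five. We do not know whether quintics are ever needed. Our argument also does not decide whether the quartics can be omitted for Grassmannians, as is expected in \cite{MM}.

\section{Schubert bundles}

\subsection{Minimal orbits and homogeneous bundles}
We take $G$ simply connected, with Lie algebra $\g$ and Borel subgroup $B$. For a dominant weight $\nu$, let $V_\nu$ be the irreducible module with highest weight vector $v_\nu$, and let $Y_\nu\subset\PP(V_\nu)$ be the orbit of $[v_\nu]$. Its hyperplane bundle is $\cO(\nu)$, and $\cL_\nu$ is the pull-back of $\cO(\nu)$ to $G/B$.

Fix a dominant weight $\lambda\ne0$ and put $V=V_\lambda$ and $X=Y_\lambda=G/P$. Let $\fp=\fl\oplus\fn$ be the Levi decomposition. A simple root $\alpha$ is \emph{marked} if $\pr\lambda\alpha>0$. We write
$$S=\Sym V^*,\qquad I=I(X),\qquad Q=I_2,\qquad A=S/I=\bigoplus_{m\geq0}V_{m\lambda}^*.$$
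The algebra $A$ is Koszul \cite{IM,Bez}. In particular $Q$ generates $I$, and the syzygies of $Q$ are generated by linear syzygies and Koszul syzygies \cite[Proposition 2.8]{Mas}.

For a $P$-module $U$, let $\cE(U)$ be the homogeneous bundle on $X$ with fiber $U^*$. By the \emph{weights} of $\cE(U)$ we mean those of $U$. If $V_\kappa^*$ occurs in $H^0(\cE(U))$, then $\kappa$ is one of these weights. Let $U_\kappa$ be the irreducible $\fl$-module of highest weight $\kappa$, and put $E_\kappa=\cE(U_\kappa)$. Then $H^0(E_\kappa)$ is $V_\kappa^*$ if $\kappa$ is dominant, and is zero otherwise.

We call a bundle \emph{positive} if it is a direct sum of bundles $E_\kappa$ with $\kappa$ dominant. A completely reducible bundle is positive exactly when all its weights pair nonnegatively with all marked coroots. Hence tensor products of positive bundles are positive.

\begin{df}
A graded $A$-module $M$ is \emph{linear} if $\Tor_i^A(M,\C)$ is concentrated in degree $i$ for all $i$. A bundle $F$ on $X$ is \emph{linear} if $H^q(F(m))=0$ for $q>0$, $m\geq0$, and the module $\Gamma(F)=\bigoplus_{m\geq0}H^0(F(m))$ is linear.
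\end{df}

For any module $M$ living in nonnegative degrees, $\Tor_i^A(M,\C)$ lives in degrees at least $i$. The long exact sequences therefore give the following.

\begin{lema}\label{lem:ses}
Let $0\to F_1\to F_2\to F_3\to0$ be exact, with $F_1$ linear. If one of $F_2$, $F_3$ is linear, so is the other, and $\Tor_i^A(\Gamma(-),\C)$ takes the sequence to a short exact sequence. \qed
\end{lema}

\begin{lema}\label{lem:diagonal}
Let $\bF$ be a complex of free $A$-modules with $\bF_i$ generated in degree $i$, for $i\geq0$. Suppose that $H_i(\bF)$ is concentrated in degree $i$ for $i\geq1$. Let $M$ live in nonnegative degrees, and let $H_0(\bF)\to M$ be bijective in positive degrees. Then $M$ is linear. If $H_0(\bF)\to M$ is surjective, so is $\bF\otimes_A\C\to\Tor^A(M,\C)$.
\end{lema}
\begin{proof}
Let $\Phi$ be the complex $\bF\to M$, with $M$ in homological degree $-1$. Then $H_i(\Phi)$ is concentrated in degree $i$ for $i\geq0$, and $H_{-1}(\Phi)$ in degree $0$. As $A$ is Koszul, $H_{n-1}(\Phi\otimes^L_A\C)$ lives in degrees $n-1$ and $n$, and only in degree $n-1$ if $H_{-1}(\Phi)=0$. Now use the exact sequence $\bF_n\otimes_A\C\to\Tor_n^A(M,\C)\to H_{n-1}(\Phi\otimes_A^L\C)$.
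\end{proof}

\subsection{Some properties of Schubert bundles}
We recall two consequences of Frobenius splitting. They pass to characteristic zero as in \cite[Section 1.6]{BK}.

\begin{fact}[{\cite[Theorems 2.3.10 and 1.2.8, Lemma 1.1.8]{BK}}]\label{fact:split}
Consider the subvarieties of $(G/B)^n$ on which the first coordinate lies in a given Schubert variety and each pair of consecutive coordinates lies in a given $G$-orbit closure. Take their images in $Y_{\nu_1}\times\dots\times Y_{\nu_n}$. Every scheme obtained from these images by unions and intersections is reduced. Its ideal sheaf and its structure sheaf, twisted by an ample line bundle, have no higher cohomology.
\end{fact}

\begin{fact}[{\cite[Theorems 1.4.8, 2.2.5 and 2.3.8]{BK}}]\label{fact:nef}
Let $W$ be a union of Schubert varieties in $G/B$, or a union of $G$-orbit closures in $(G/B)^2$. A globally generated line bundle on the ambient variety has no higher cohomology on $W$, and all its sections on $W$ extend.
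\end{fact}

\begin{df}
Let $Z\subset Y_\nu$ be nonempty, closed and $P$-stable, with linear span $\langle Z\rangle\subset V_\nu$. We call $\cS(Z)=\cE(\langle Z\rangle)$ a \emph{Schubert bundle}. A bundle is \emph{good} if it has a filtration whose quotients are Schubert bundles.
\end{df}

For example, $\cS(P[v_\nu])=E_\nu$. By Fact \ref{fact:nef}, $\cS(Z)$ is the direct image of $\cO(\nu)$ from $\cZ=G\times_PZ\subset X\times Y_\nu$, and the higher direct images vanish. For dominant $\mu$, the cohomology of $E_\mu\otimes\cS(Z)$ is that of $\cL_\mu\boxtimes\cL_\nu$ on the preimage of $\cZ$ in $(G/B)^2$. Applying Fact \ref{fact:nef} again, we get:

\begin{lema}\label{lem:mult}
We have $H^0(\cS(Z))=V_\nu^*$. If $F$ is good and $E$ is positive, then $F\otimes E$ has no higher cohomology and $H^0(F)\otimes H^0(E)\to H^0(F\otimes E)$ is surjective. \qed
\end{lema}

\begin{lema}[Chain Lemma]\label{lem:chain}
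Let $F$ be good. Then $F$ is linear. Moreover, let $M$ and $M'$ be either
\begin{itemize}
\item[(a)] $\Gamma(F')$ and $\Gamma(F\otimes F')$, where $F'$ is good, or
\item[(b)] $\bigoplus_{m\geq0}H^0(W,\cL_{\mu+m\lambda})$ and $\bigoplus_{m\geq0}H^0(W,F\otimes\cL_{\mu+m\lambda})$, where $\mu$ is dominant and $W\subset G/B$ is a union of Schubert varieties.
\end{itemize}
Then $\Tor_i^A(\Gamma(F),M)$ is concentrated in degree $i$ for $i\geq1$, and $\Gamma(F)\otimes_AM\to M'$ is bijective in positive degrees. The sheaves defining $M'_m$ have no higher cohomology for $m\geq1$.
\end{lema}
\begin{proof}
The assertions, taken together, are stable under extensions. So let $F=\cS(Z)$ with $Z\subset Y_\nu$, and in case (a) let $F'=\cS(Z')$ with $Z'\subset Y_\mu$. Fix $m\geq1$. On the variety of chains
$$(y,x_1,\dots,x_m,y')\in Y_\nu\times X^m\times Y_\mu$$
take the ample line bundle $\cL=\cO(\nu)\boxtimes\cO(1)^{\boxtimes m}\boxtimes\cO(\mu)$. The $m+1$ links of a chain define closed conditions:
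$$(x_1,y)\in\cZ,\qquad x_i=x_{i+1}\quad(1\leq i<m),\qquad (x_m,y')\in\cZ'.$$
For a set $J$ of links, let $C_J$ be the locus where the corresponding conditions hold. By Fact \ref{fact:split}, the complex with terms $\bigoplus_{|J|=k}\cO_{C_J}$ resolves the ideal of the union of the $m+1$ loci, and stays a resolution after twisting by $\cL$ and taking sections. Thus the complex of the spaces $H^0(C_J,\cL)$ is exact except at $J=\emptyset$.

If $J$ omits $i+1$ links, then $H^0(C_J,\cL)=\Gamma(F)_a\otimes A_{c_1}\otimes\dots\otimes A_{c_i}\otimes M_b$, where $c_1,\dots,c_i\geq1$ and $a+\sum c_k+b=m$. If $J$ omits none, this space is $M'_m$. So our complex is the degree $m$ part of the normalized bar complex computing $\Tor^A(\Gamma(F),M)$, augmented by $M'_m$. The term $J=\emptyset$ has homological degree $m$. This proves (a).

For (b), let $y'$ range over the image of $W$ in $Y_\mu$, and replace $\cZ'$ by the image of $W$ in $X\times Y_\mu$. Passing from $W$ to these images does not change cohomology, by Fact \ref{fact:nef}. Finally, deleting $y'$ and its link gives the bar complex for $\Tor^A(\Gamma(F),\C)$. Together with Lemma \ref{lem:mult}, this shows that $F$ is linear.
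\end{proof}

\section{The ring of the tangent bundle}
Let $T=\g v_\lambda\subset V$ be the affine tangent space and put $\cP=\cE(T)$. There is an exact sequence $0\to\Omega^1_X(1)\to\cP\to\cO(1)\to0$. The elements of
$$\cT=\bigoplus_{m,j\geq0}\cT_{m,j},\qquad \cT_{m,j}=H^0(X,S^j\cP(m)),$$
are the functions of a point $u\in\hat X\setminus\{0\}$ and a tangent vector $v\in T_u\hat X$. Here $m$ is the degree in $u$ and $j$ is the degree in $v$. We write $\cT_m=\bigoplus_j\cT_{m,j}$. The ring $\cT$ is an $A$-algebra through $u$, and an $S$-algebra through $v$.

\begin{thm}\label{thm:tangent}
All the bundles $S^j\cP$ are linear. The algebra
$$\Tor^A(\cT,\C)=\bigoplus_j\Tor^A(\Gamma(S^j\cP),\C)$$
is generated by its part with $j=1$.
\end{thm}

In this section we prove the theorem when \emph{all marked roots are long}. This is automatic for simply laced groups. The general case is reduced to this one in the Appendix.

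\subsection{A filtration of the symmetric powers}
The space $T$ has a basis formed by $t=v_\lambda$ and the vectors $z_\beta=f_\beta v_\lambda$, where $\beta$ runs over the roots of $\fn$ and $e_\beta,f_\beta$ are root vectors. Let $\Sigma$ be the set of marked roots with $\pr\lambda\alpha=1$. As marked roots are long,
\begin{equation}\label{eq:long}
\pr{\lambda-\beta}\alpha\geq0\quad\text{for every marked }\alpha\text{ and every root }\beta,\text{ unless }\beta=\alpha\in\Sigma.
\end{equation}
In the exceptional case the pairing is $-1$.

For $\alpha\in\Sigma$, let $\Phi_\alpha$ be the set of roots with coefficient one on $\alpha$ and zero on the other marked roots. The $z_\gamma$ with $\gamma\in\Phi_\alpha$ span the irreducible $\fl$-module $U_{\lambda-\alpha}$. Put
$$T'=\bigoplus_{\alpha\in\Sigma}U_{\lambda-\alpha},\qquad T_1=\C t\oplus T'.$$
Then $T_1$ is a $P$-submodule of $T$. Let $T''$ be the sum of the composition factors of $T/T_1$. By \eqref{eq:long}, the bundle $\cE(T'')$ is positive.

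For a dominant weight $\nu$ and a set $J$ of marked roots with $\pr\nu\alpha>0$, let $\cS(\nu,J)$ be the following Schubert bundle. Its variety $Z\subset Y_\nu$ is swept out under $P$ by the point $[v_\nu]$ and the Schubert curves through it in the directions $\alpha\in J$. Thus $\langle Z\rangle$ is generated as a $P$-module by the $B$-module
$$D=\C v_\nu\oplus\bigoplus_{\alpha\in J}\ \bigoplus_{s=1}^{\pr\nu\alpha}\C f_\alpha^sv_\nu .$$

\begin{prop}\label{prop:good}
The bundle $S^j\cP$ has a filtration whose quotients are of the form $\cS(\nu,J)$.
\end{prop}
\begin{proof}
The module $S^jT$ has a filtration with associated graded module $S^j(T_1\oplus T'')$, so we work with the latter. On it, $e_\gamma$ acts as a nonzero multiple of $t\,\partial/\partial z_\gamma$ if $\gamma\in\Phi_\alpha$ for some $\alpha\in\Sigma$. The other root vectors of $\fn$ act as zero.

\smallbreak\noindent{\it Step 1}. Let $N_{k,\kappa}$ be the space of $\fl$-highest weight vectors of weight $\kappa$ in $S^k(T'\oplus T'')$. Suppose that $N_{k',\kappa'}\ne0$ and $\pr{\kappa'}\alpha=-s<0$. By \eqref{eq:long}, we have $\alpha\in\Sigma$, and every monomial of weight $\kappa'$ is divisible by $z_\alpha^s$. Since $z_\alpha$ is itself a highest weight vector,
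\begin{equation}\label{eq:divide}
N_{k',\kappa'}=z_\alpha^sN_{k,\kappa},\qquad k=k'-s,\quad \kappa=\kappa'-s(\lambda-\alpha),\quad \pr\kappa\alpha=0.
\end{equation}
For two distinct marked roots $\alpha,\alpha'$, every weight of $T'\oplus T''$ pairs nonnegatively with $\alpha^\vee+\alpha'^\vee$. Hence $\alpha$ is unique and $\kappa$ is dominant.

For $k\leq j$ and $\kappa$ dominant, put $a=j-k$ and $\nu=\kappa+a\lambda$. Let $J=\{\alpha\in\Sigma:\pr\kappa\alpha=0\}$ if $a>0$, and $J=\emptyset$ if $a=0$. We call the $\fl$-module generated by
$$M=t^aN_{k,\kappa}\oplus\bigoplus_{\alpha\in J}\bigoplus_{s=1}^a t^{a-s}z_\alpha^sN_{k,\kappa}$$
a \emph{block of level $k$}. By \eqref{eq:divide}, the $\fl$-module $S^j(T_1\oplus T'')$ is the direct sum of the blocks.

\smallbreak\noindent{\it Step 2}. Call the $\fl$-module generated by $t^{j-k'}N_{k',\kappa'}$ the piece $(k',\kappa')$. For $\gamma\in\Phi_{\alpha'}$, the operator $e_\gamma$ maps it to the sum of the pieces $(k'-1,\kappa'-\lambda+\gamma')$ with $\gamma'\in\Phi_{\alpha'}$.

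If $\kappa'$ is dominant, these pieces have smaller level. Suppose instead that $\pr{\kappa'}\alpha=-s<0$. For $\gamma'\ne\alpha$ we have $\pr{\kappa'-\lambda+\gamma'}\alpha\leq-s$, so the level again drops. For $\gamma'=\alpha$ we stay in the same block, with $s$ replaced by $s-1$. Therefore the level defines a filtration by $P$-submodules, and the associated graded module is the direct sum of the blocks.

\smallbreak\noindent{\it Step 3}. In this graded module, $M$ is $B$-stable. Indeed, the only nonzero actions of simple root vectors on $M$ are
$$e_\alpha:\ t^{a-s}z_\alpha^sN_{k,\kappa}\longrightarrow t^{a-s+1}z_\alpha^{s-1}N_{k,\kappa}.$$
Such a map is $t\,\partial/\partial z_\alpha$ followed by an isotypic projection. Use the standard Hermitian product on polynomials that is invariant under the compact form of $\fl$. Up to a scalar and the power of $t$, our map is then adjoint to multiplication by $z_\alpha$. It is therefore bijective, by \eqref{eq:divide}. Since $\pr\nu\alpha=a$ for $\alpha\in J$, we obtain $M\cong N_{k,\kappa}\otimes D$ as $B$-modules.

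The graph of this isomorphism is $B$-stable and consists of $\fl$-highest weight vectors. The $\fl$-module it generates is therefore $P$-stable, and projects bijectively onto the block and onto $N_{k,\kappa}\otimes\langle Z\rangle$. So the block gives a direct sum of copies of $\cS(\nu,J)$.
\end{proof}

\subsection{Generators}

\begin{prop}\label{prop:gen}
The algebra $\cT_0$ is generated by $\cT_{0,1}$.
\end{prop}
\begin{proof}
Put $\cP_1=\cE(T_1)$ and $\Omega'=\cE(T')\subset\cP_1$. The preceding proof shows that $\Sym(\cP_1\oplus\cE(T''))$ has no higher cohomology. Its ring of sections is therefore the associated graded ring of $\cT_0$ for a multiplicative filtration. The same proof with $T''=0$ shows that $S^j\cP_1$ is good. By Lemma \ref{lem:mult}, it suffices to show that $\bigoplus_jH^0(S^j\cP_1)$ is generated by $V^*$.

With $N_{k,\kappa}$ now taken inside $S^kT'$, we have
$$H^0(S^j\cP_1)=\bigoplus_{k\leq j,\ \kappa\text{ dominant}}N_{k,\kappa}^*\otimes V^*_{\kappa+(j-k)\lambda}.$$
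For fixed $j$, the highest weight of a summand determines $k$. Multiplication by a highest weight vector of $V^*$ is injective and preserves highest weight vectors. Comparing multiplicities, the summands with $k<j$ lie in $V^*\cdot H^0(S^{j-1}\cP_1)$. The summands with $k=j$ form $H^0(S^j\Omega')$, which is zero for $j=1$.

Write $S^2T'=U'\oplus\bigoplus_{\alpha\in\Sigma}U_{2(\lambda-\alpha)}$ and let $E=\cE(U')$. By \eqref{eq:divide}, $E$ is positive. Kostant's theorem for the $\fl$-modules $U_{\lambda-\alpha}$ shows that, for $j\geq2$, the cokernel of $E\otimes S^{j-2}\Omega'\to S^j\Omega'$ is $\bigoplus_\alpha E_{j(\lambda-\alpha)}$. This cokernel has no sections, and all the bundles involved are completely reducible. Hence $H^0(S^j\Omega')$ lies in the image of $H^0(E\otimes S^{j-2}\cP_1)$. By Lemma \ref{lem:mult}, that image is $H^0(E)\cdot H^0(S^{j-2}\cP_1)$.

It remains to see that $H^0(E)$ comes from $S^2V^*$. Quadrics in $Q$ vanish on $t\cdot T$, so they restrict to sections of $S^2\Omega'$, that is, of $E$. A $G$-submodule of $H^0(E)$ that generates $E$ is the whole space. Since $Q^\perp=V_{2\lambda}$, it is enough to prove that $V_{2\lambda}\cap S^2T'\subset\bigoplus_\alpha U_{2(\lambda-\alpha)}$.

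Grade by \emph{depth}, the sum of the coefficients on the marked roots. An element of $V_{2\lambda}$ of depth two has the form $\eta\cdot t^2$, where
$$\eta=\sum c_{\gamma\gamma'}f_\gamma f_{\gamma'}+\sum c_\beta f_\beta,$$
with $c_{\gamma\gamma'}$ symmetric, $\gamma,\gamma'$ of depth one and $\beta$ of depth two. It equals $2\sum c_{\gamma\gamma'}z_\gamma z_{\gamma'}+2t\cdot(\eta t)$, so it lies in $S^2T'$ only if $\eta t=0$. Now $V$ is the quotient of the parabolic Verma module by the submodule generated by the vectors $f_\alpha^{\pr\lambda\alpha+1}t$, for $\alpha$ marked. Its relations of depth two thus form the $\fl$-module generated by the $f_\alpha^2t$ with $\alpha\in\Sigma$. This gives the required inclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tangent} for long marked roots]
Linearity follows from Proposition \ref{prop:good} and Lemma \ref{lem:chain}. Let $\bF$ be the tensor product of the minimal resolutions of $\Gamma(\cP)$ and $\Gamma(S^{j-1}\cP)$. Let $M$ be the image of $H_0(\bF)$ in $\Gamma(\cP\otimes S^{j-1}\cP)$. By Lemmas \ref{lem:chain} and \ref{lem:diagonal}, $\bF\otimes_A\C\to\Tor^A(M,\C)$ is surjective.

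By Proposition \ref{prop:gen}, $\Gamma(S^j\cP)$ is generated by products of $j$ sections of $\cP$. Polarization therefore maps it into $M$, and splits the multiplication $M\to\Gamma(S^j\cP)$. Hence
$$\Tor^A(\Gamma(\cP),\C)\otimes\Tor^A(\Gamma(S^{j-1}\cP),\C)\longrightarrow\Tor^A(\Gamma(S^j\cP),\C)$$
is surjective.
\end{proof}

\section{Syzygies and the Casimir operator}
From now on $\lambda$ is arbitrary. We put
$$\Theta=H^0(X,\Omega_X^1(1)),\qquad e=0\ \text{ if }\Theta=0,\qquad e=1\ \text{ otherwise}.$$
Then $\cT_{0,1}=V^*\oplus\Theta$, where $V^*$ consists of the functions $\ell(v)$.

\subsection{The Casimir identity}
Let $\xi_1,\dots,\xi_n$ be an orthonormal basis of $\g$ for the Killing form, and let $\xi_0=\sqrt{-(\lambda,\lambda)}\,\mathrm{Id}_V$. Kostant's identity and its derivative read
\begin{equation}\label{eq:kostant}
\sum_a\xi_au\otimes\xi_au=0,\qquad \sum_a(\xi_au\otimes\xi_av+\xi_av\otimes\xi_au)=0,
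\end{equation}
for $u\in\hat X\setminus\{0\}$ and $v\in T_u\hat X$. Let $L_a$ be the Lie derivative along $\xi_a$, and write $\ell_a=L_a\ell$ for $\ell\in V^*$. By \eqref{eq:kostant}, the quadric $q_{\ell,k}=\sum_a\ell_ak_a$ belongs to $Q$ for all $\ell,k\in V^*$.

For two $G$-modules $M,M'$, homogeneous of total degrees $d,d'$, define
$$\Delta=-\sum_aL_a\otimes L_a\quad\text{on }M\otimes M'.$$
This is $dd'(\lambda,\lambda)$ minus the split Casimir operator. It is Hermitian for products invariant under the compact form of $G$. On $V_\kappa^*\otimes V_{\kappa'}^*$ the eigenvalues of the split Casimir operator are at most $(\kappa,\kappa')$, with equality only on the Cartan component.

Call $M$ \emph{small} if $(\kappa,\lambda)<d(\lambda,\lambda)$ for each constituent $V_\kappa^*$ of $M$. The constituents of $\Theta$ have $\kappa=\lambda-\beta$ with $\beta$ a root of $\fn$, so $\Theta$ is small. A subquotient of $(V^*\oplus\Theta)^{\otimes d}$ is small unless it contains $V_{d\lambda}^*$. We deduce:

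\begin{lema}\label{lem:positive}
On $V^*\otimes V^*$ the operator $\Delta$ is positive semidefinite, and its image is the kernel of $V^*\otimes V^*\to A_2$. It is positive definite on $\Theta\otimes\Theta$, and on $V^*\otimes M$ for $M$ small. \qed
\end{lema}

\begin{lema}\label{lem:T}
The $S$-module $\bT_i=\Tor_i^A(\cT,\C)$ is generated in degrees $j\leq i+e$.
\end{lema}
\begin{proof}
By Theorem \ref{thm:tangent}, $\bT_i$ is generated in degrees $j\leq i$ over $\bT_0=\cT_0$, and $\cT_0$ is generated as an algebra by $V^*\oplus\Theta$. So it suffices to show that $\Theta\cdot\Theta\subset V^*\cdot\cT_{0,1}$.

View $\vartheta,\vartheta'\in\Theta$ as one-forms on $\hat X\setminus\{0\}$, and let $\iota_a$ be contraction with $\xi_a$. Since $\iota_a\vartheta\in A_1$, Cartan's formula gives $L_a\vartheta\equiv\iota_ad\vartheta$ modulo $V^*$. By \eqref{eq:kostant} we have $\sum_a(\iota_ad\vartheta)(\iota_ad\vartheta')=0$ in $\cT_{0,2}$. Thus $\sum_aL_a\vartheta\cdot L_a\vartheta'\in V^*\cdot\cT_{0,1}$, and $\Delta$ is invertible on $\Theta\otimes\Theta$.
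\end{proof}

\subsection{A homotopy on the Koszul complex}
Let $\bK=\cT\otimes\bigwedge V^*$ be the Koszul complex of the $S$-algebra $\cT$. We write $\ell(\theta)$ for the exterior generator attached to $\ell\in V^*$, and give it bidegree $(m,j)=(0,1)$. For a basis $x_i$ of $V^*$, put $\partial_i=\partial/\partial x_i(\theta)$. The differential is $\partial=\sum_ix_i(v)\partial_i$. Let
$$H_p(m)_j=\Tor_p^S(\cT_m,\C)_j$$
be the homology in bidegree $(m,j)$. It vanishes for $j<p$.

For $j\geq1$, the module $H_p(m)_j$ is small. Indeed, let $x$ be a highest weight vector of $V^*$. The only copies of $V^*_{(m+j)\lambda}$ in bidegree $(m,j)$ are generated by $x(u)^mx(v)^j$ and $x(u)^mx(v)^{j-1}x(\theta)$, and they cancel.

For $q\in Q$, with polar form $q(\cdot,\cdot)$, the element $dq=2q(u,\theta)$ is a cycle. Let $dQ\subset H_1(1)_1$ be the space of these classes. Let $\iota_a$ now denote the derivation of $\cT$ that differentiates in $v$ in the direction $\xi_au$, extended by zero on the exterior generators. For $\ell\in V^*$ define derivations of $\bK$ by
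$$h_\ell=\sum_a\ell_a(\theta)\,\iota_a,\qquad \Gamma_\ell=\sum_a\ell_a(u)\,L_a,\qquad D_\ell=\sum_i dq_{\ell,x_i}\,\partial_i .$$
Note that $h_\ell$ is $A$-linear. We claim that
\begin{equation}\label{eq:homotopy}
\partial h_\ell+h_\ell\partial=D_\ell-\Gamma_\ell.
\end{equation}
Both sides are derivations. On $\cT$, the identity says that the vector field $\sum_a(\ell_a(u)L_a+\ell_a(v)\iota_a)$ vanishes, which is \eqref{eq:kostant}. On $k(\theta)$, both sides give $\sum_a\ell_a(\theta)k_a(u)$.

\begin{lema}\label{lem:d1}
For $j\geq1$ we have $A_1\cdot H_p(m)_j\subset dQ\cdot H_{p-1}(m)_{j-1}$.
\end{lema}
\begin{proof}
For a cycle $z$, multiplication sends $\Delta(\ell\otimes z)$ to $-\Gamma_\ell z$. By \eqref{eq:homotopy}, this is homologous to $-\sum_idq_{\ell,x_i}\partial_iz$, and the $\partial_iz$ are cycles. The operator $\Delta$ is invertible on $V^*\otimes H_p(m)_j$.
\end{proof}

Let $\Pi_i=\Tor_i^A(\C,\C)$, so that $\Pi_1=V^*$ and $\Pi_2=\ker(V^*\otimes V^*\to A_2)$. Tensor the linear resolution $\Pi_\bullet\otimes A$ of $\C$ with $\cT$. By Theorem \ref{thm:tangent}, we get for each $m$ an exact sequence of graded $S$-modules
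$$0\to\bT_m\to\Pi_m\otimes\cT_0\to\dots\to\Pi_1\otimes\cT_{m-1}\to\cT_m\to0 .$$
Taking Koszul complexes gives a spectral sequence that converges to zero. Thus $H_p(m)_j$ is exhausted by the images of successive differentials $d^i$, defined on subspaces of
\begin{equation}\label{eq:sources}
\Pi_i\otimes H_{p-i+1}(m-i)_j\quad(1\leq i\leq m),\qquad \Tor^S_{p-m}(\bT_m,\C)_j\quad(i=m+1).
\end{equation}
For $m\geq1$ the map $d^1$ is multiplication by $A_1$, which is controlled by Lemma \ref{lem:d1}. The next lemma does the same for $d^2$.

\begin{lema}\label{lem:d2}
Let $m\geq2$ and $j\geq1$. Suppose that $H_{p-1}(m-1)_j=0$ and $H_{p-2}(m-2)_{j-1}=0$. Then the images of $d^1$ and $d^2$ in $H_p(m)_j$ are contained in $dQ\cdot H_{p-1}(m-1)_{j-1}$.
\end{lema}
\begin{proof}
Let $C$ be a $G$-stable space of cycles representing $H_{p-1}(m-2)_j$. By the first assumption there is an equivariant map $b:V^*\otimes C\to\bK$ with $\partial b(k\otimes z)=k(u)z$. Up to sign, $d^2$ is the restriction to $\Pi_2\otimes C$ of
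$$\varphi:V^*\otimes V^*\otimes C\to\bK,\qquad \varphi(\ell\otimes k\otimes z)=\ell(u)\,b(k\otimes z).$$

Fix $\ell,k,z$, and write $b=b(k\otimes z)$ and $\omega_i=dq_{\ell,x_i}$. By the second assumption, $\partial_iz=\partial w_i$ for some $w_i$. Formula \eqref{eq:homotopy} gives $-\Gamma_\ell z=\partial(h_\ell z+\sum_i\omega_iw_i)$. Hence
$$c=b(\Delta(\ell\otimes z))-h_\ell z-\sum_i\omega_iw_i$$
is a cycle. Let $s$ exchange the first two tensor factors, and let subscripts indicate the factors on which $\Delta$ acts. Then
\begin{align*}
\varphi\big((\Delta_{12}+\Delta_{13})(\ell\otimes k\otimes z)\big)&=-\Gamma_\ell b=\partial h_\ell b+k(u)h_\ell z-\sum_i\omega_i\partial_ib,\\
\varphi\big(s\Delta_{13}(\ell\otimes k\otimes z)\big)&=k(u)\Big(c+h_\ell z+\sum_i\omega_iw_i\Big).
\end{align*}
Put $\Psi=\Delta_{12}+(1-s)\Delta_{13}$. Subtracting, we find
$$\varphi\Psi(\ell\otimes k\otimes z)=\partial h_\ell b-k(u)c-\sum_i\omega_i\big(\partial_ib+k(u)w_i\big).$$
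Each $\partial_ib+k(u)w_i$ is a cycle. By Lemma \ref{lem:d1}, the right-hand side is therefore a cycle with class in $dQ\cdot H_{p-1}(m-1)_{j-1}$.

It remains to show that the image of $\Psi$ contains $\Pi_2\otimes C$. Let $y$ be in the kernel of the adjoint $\Psi^*=\Delta_{12}+\Delta_{13}(1-s)$, and put $w=(1-s)y$. Since $\Delta_{12}$ commutes with $s$,
$$0=\langle\Psi^*y,w\rangle=\tfrac12\langle\Delta_{12}w,w\rangle+\langle\Delta_{13}w,w\rangle .$$
As $C$ is small, Lemma \ref{lem:positive} forces $w=0$, and then $\Delta_{12}y=0$. Thus the image of $\Psi$ contains the image of $\Delta_{12}$, which is $\Pi_2\otimes C$.
\end{proof}

\begin{prop}\label{prop:homology}
The following hold.
\begin{enumerate}
\item $H_0(0)_j=0$ for $j>e$, and $H_0(m)=A_m$ for $m\geq1$.
\item $H_1(1)_j=0$ for $j>1+e$, and $H_1(m)=A_{m-1}\cdot dQ$ for $m\geq2$.
\item $H_2(2)_j=0$ for $j>2+e$, and $H_2(m)=A_{m-2}\cdot dQ\cdot dQ$ for $m\geq4$.
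\end{enumerate}
\end{prop}
\begin{proof}
We go through the sources \eqref{eq:sources}. For $m=p$, the last source vanishes in degrees $j>p+e$, by Lemma \ref{lem:T}. For $m>p$ it is zero.

(1) For $m=0$ there is no other source. For $m\geq1$ only $d^1$ contributes, and its image is zero in degrees $j\geq1$ by Lemma \ref{lem:d1}.

(2) For $m=1$ and $j>1+e$, the image of $d^1$ lies in $dQ\cdot H_0(0)_{j-1}=0$. For $m\geq2$ only $d^1$ and $d^2$ contribute. Lemma \ref{lem:d2} applies by (1), and gives $H_1(m)=dQ\cdot H_0(m-1)$.

(3) For $m=2$ and $j>2+e$, Lemma \ref{lem:d2} applies by (1) and (2). It gives $H_2(2)_j\subset dQ\cdot H_1(1)_{j-1}=0$. For $m\geq4$ and $j\geq2$, both $H_1(m-2)_j$ and $H_0(m-3)_j$ vanish. So only $d^1$ contributes, and $H_2(m)=dQ\cdot H_1(m-1)$.
\end{proof}

\subsection{Relations among the polar forms}
We regard $A\otimes S$ as a ring of functions of $u\in\hat X$ and $v\in V$. Let $q_1,\dots,q_r$ be a basis of $Q$, and consider
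$$\delta:Q\otimes A\otimes S\to A\otimes S,\qquad \sum q_i\otimes b_i\mapsto\sum b_i\,q_i(u,v).$$
We give $Q$ bidegree $(1,1)$. Let $\cR_m$ be the part of $\ker\delta$ of degree $m$ in $u$.

\begin{prop}\label{prop:relations}
The following hold.
\begin{enumerate}
\item The natural map $(\coker\delta)_m\to\cT_m$ is bijective for $m\geq2$.
\item The $S$-module $\cR_2$ is generated in degrees $j\leq2+e$.
\item For $m\geq4$, $\cR_m$ lies in the $A\otimes S$-module generated by the elements $\sum q_i\otimes\ell_i(u)$, for linear syzygies $\sum\ell_iq_i=0$, and the Koszul elements $q_i\otimes q_k(u,v)-q_k\otimes q_i(u,v)$.
\end{enumerate}
\end{prop}
\begin{proof}
Proposition \ref{prop:homology} gives (1). Hence, for $m\geq2$, the minimal generators of $\cR_m$ in degree $j\geq2$ correspond to $H_2(m)_j$. Under this correspondence, the class $f\,dq_i\,dq_k$ gives $f$ times a Koszul element, up to a scalar. This proves (2), and proves (3) apart from the generators of degree $j=1$.

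Those generators lie in $\cR'=\ker(Q\otimes A\to V^*\otimes A)$. The cokernel of this map is the module $\Omega_A$ of K\"ahler differentials, graded by $m$. By Proposition \ref{prop:homology}, the map from $\Omega_A$ to the linear module $\Gamma(\cP)$ has its cokernel in degree $0$ and its kernel in degree $1$. Since $A$ is Koszul, $\Tor_2^A(\Omega_A,\C)$ lives in degrees at most $3$. So $\cR'$ is generated in degrees $m\leq3$.

The quotient of $\cR'$ by the linear syzygies is the kernel $\tau$ of $I/I^2\to V^*\otimes A$. If $F\in I$ has all its partial derivatives in $I$, then
$$\sum_a\ell_a\,L_aF=\sum_iq_{\ell,x_i}\frac{\partial F}{\partial x_i}\in I^2.$$
The graded pieces of $I$ are small, so Lemma \ref{lem:positive} gives $A_1\tau=0$. Therefore $\tau$ vanishes in degrees $m\geq4$.
\end{proof}

\section{The secant variety}

\subsection{Equations}
For $x,y\in\hat X$ put $u=x-y$ and $v=x+y$. In these coordinates, $A\otimes A$ is the quotient of $\C[u,v]=S\otimes S$ by the ideal generated by
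$$g_i=q_i(u)+q_i(v),\qquad g_i'=q_i(u,v).$$
The ideal $I(\sigma(X))$ is the intersection of this ideal with $\C[v]$.

\begin{thm}\label{thm:equations}
The ideal of $\sigma(X)$ is generated in degree at most $4+e$. More precisely, it is generated by the polynomials $\sum a_i(v)q_i(v)$, where the $a_i$ are forms of degree at most $2+e$ such that $\sum a_i(v)q_i(u)$ lies in the ideal generated by the polar forms $q_i(u,v)$.
\end{thm}
\begin{proof}
Let $F\in I(\sigma(X))$ and write $F=\sum a_ig_i+\sum b_ig_i'$. Averaging over $u\mapsto-u$, we may assume that the $a_i$ are even in $u$ and the $b_i$ are odd. Then
$$m=\max_i\,\{\deg_ua_i+2,\ \deg_ub_i+1\}$$
is even. Choose such an expression with $m$ minimal.

\smallbreak\noindent{\it Step 1}. We show that $m\leq2$. Suppose that $m\geq4$. The terms of degree $m$ in $u$ give a syzygy
$$\sum\bar a_i\,q_i(u)+\sum\bar b_i\,q_i(u,v)=0.$$
We claim that it is a combination of Koszul syzygies among the polynomials $q_i(u)$, $q_i(u,v)$, and of the syzygies
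\begin{equation}\label{eq:linear}
\sum\ell_i(u)q_i(u)=0,\qquad \sum\ell_i(v)q_i(u)+2\sum\ell_i(u)q_i(u,v)=0,
\end{equation}
where $\sum\ell_iq_i=0$ is a linear syzygy.

Indeed, $(\bar b_i)$ defines an element of $\cR_m$. By Proposition \ref{prop:relations}(3), after subtracting such syzygies we may assume that every $\bar b_i$ lies in the ideal of the $q_k(u)$. Subtracting further Koszul syzygies, we may assume that $\bar b_i=0$. Then $(\bar a_i)$ is a syzygy of the $q_i(u)$, so it is a combination of linear and Koszul syzygies. This proves the claim.

Each of these syzygies is the top part of a syzygy among the $g_i$ and $g_i'$. This is clear for the Koszul syzygies. For \eqref{eq:linear}, take the odd and even parts in $u$ of $\sum\ell_i(u+v)q_i(u+v)=0$:
$$\sum\ell_i(u)g_i+2\sum\ell_i(v)g_i'=0,\qquad \sum\ell_i(v)g_i+2\sum\ell_i(u)g_i'=0.$$
Subtracting the corresponding combination from our expression, and averaging again, lowers $m$. This contradicts minimality.

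\smallbreak\noindent{\it Step 2}. Now the $a_i$ depend only on $v$ and the $b_i$ are linear in $u$. Separating degrees in $u$, we get
$$\sum a_i(v)q_i(u)+\sum b_i\,q_i(u,v)=0,\qquad F=\sum a_i(v)q_i(v).$$
The first equation says that $(b_i)\in\cR_2$. Conversely, each element of $\cR_2$ satisfies this equation for unique $a_i$, and the resulting $F$ belongs to $I(\sigma(X))$. We thus have a surjection of $S$-modules $\cR_2\to I(\sigma(X))$, which takes degree $j$ to degree $j+2$. Proposition \ref{prop:relations}(2) finishes the proof.
\end{proof}

\subsection{The coordinate ring}
Let $(A\otimes A)^+$ be the ring of invariants under the exchange of the two factors. It is a normal domain.

\begin{thm}\label{thm:normal}
The variety $\sigma(X)$ is projectively normal. For every $d$ there is an isomorphism of $G$-modules
$$\C[\sigma(X)]_d\ \oplus\bigoplus_{\substack{2\leq m\leq d\\ m\text{ even}}}H^0(X,S^{d-m}\cP(m))\ \cong\ \Big(\bigoplus_{a+b=d}V_{a\lambda}^*\otimes V_{b\lambda}^*\Big)^{+}.$$
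\end{thm}
\begin{proof}
For even $m\geq0$, let $F_m\subset(A\otimes A)^+$ be the image of the polynomials that are even in $u$ and have degree at most $m$ in $u$. Then $F_0=\C[\sigma(X)]$. For $m\geq2$, taking top parts gives a surjection $(\coker\delta)_m\to F_m/F_{m-2}$.

Let $\ord$ be the order of vanishing on $\hat X\times\hat X$ along the antidiagonal $v=0$. Away from the origin, $v$ identifies the normal space of the antidiagonal with $T_u\hat X$. A homogeneous element $f\in F_m$ of total degree $d$ has $\ord f\geq d-m$, and its term of order $d-m$ is the image of its top part in $\cT_{m,d-m}$. So the isomorphism of Proposition \ref{prop:relations}(1) factors as
$$(\coker\delta)_m\longrightarrow F_m/F_{m-2}\longrightarrow\cT_m .$$
Both arrows are therefore bijective, which gives the stated decomposition.

It also follows that a homogeneous element $f\in F_m\setminus F_{m-2}$, with $m\geq2$, has order exactly $\deg f-m$. Hence a homogeneous $f\in(A\otimes A)^+$ belongs to $F_0$ if and only if $\ord f\geq\deg f$. Since $\ord$ is a valuation, this inequality holds for every homogeneous element that is integral over $F_0$. Thus $F_0$ is integrally closed in the normal domain $(A\otimes A)^+$, and so it is normal.
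\end{proof}

The bundles $S^j\cP(m)$ have no higher cohomology, by Theorem \ref{thm:tangent}. Their spaces of sections are therefore given by Bott's theorem, applied to the composition factors. This makes the character of $\C[\sigma(X)]_d$ explicit. For instance,
$$\C[\sigma(X)]_3\oplus H^0(X,\Omega^1_X(3))\cong V_{2\lambda}^*\otimes V_\lambda^* .$$
The case of cubics on Grassmannians is treated in \cite[Section 5.3]{MM}.

\subsection{Minuscule and cominuscule varieties}
\begin{proof}[Proof of Corollary \ref{cor:intro}]
No quadric contains $\sigma(X)$, so for the first assertion we only have to check that $\Theta=0$. For a cominuscule variety with marked root $\alpha$ we have $\Omega^1_X(1)=E_{\lambda-\alpha}$, and $\lambda-\alpha$ is not dominant. Every minuscule variety is cominuscule for its automorphism group. For the symplectic Grassmannian of $k$-planes in $\C^{2n}$, with $k<n$, the composition factors of $\Omega^1_X(1)$ have highest weights $\lambda-\varepsilon_k+\varepsilon_{k+1}$ and $\lambda-2\varepsilon_k$. Neither is dominant. The vanishing of $\Theta$ passes to Segre products by the K\"unneth formula.

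Now let $X$ be the spinor variety of type $D_n$, with $n\geq7$. Let $V^0\subset V$ be the half-spin module generated by $v_\lambda$ under a Levi subgroup of type $D_7$, and let $X^0\subset X$ be its minimal orbit. The equivariant projection $V\to V^0$ is a limit of elements of $G\times\C^*$, so it retracts $\hat X$ onto $\hat X^0$. Hence restriction maps $I(\sigma(X))$ onto $I(\sigma(X^0))$. The latter ideal is nonzero and generated by quartics \cite{LW09}, so the former is not generated by cubics.
\end{proof}

\section{Appendix - Short roots}
We prove Theorem \ref{thm:tangent} for arbitrary $\lambda$. Embed $G$ in a group $\tilde G$ by enlarging each simple factor that is not simply laced:
$$Sp_{2n}\subset SL_{2n},\qquad Spin_{2n+1}\subset Spin_{2n+2},\qquad F_4\subset E_6,\qquad G_2\subset Spin_7 .$$
Objects attached to $\tilde G$ will carry a tilde. For compatible Borel subgroups, simple roots restrict to simple roots. In the enlarged factors, a long simple root has one preimage and a short one has two. The nonzero weights of $\tilde\g/\g$ are short roots.

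In each enlarged factor, the short simple roots form a chain. We choose preimages for them that form one end of the larger diagram, taking the long end for $G_2$. Every dominant weight $\mu$ of $G$ is then the restriction of a dominant weight $\tilde\mu$ that vanishes on the coroots of the preimages not chosen. All the marked roots of $\tilde\lambda$ are long, so Section 3 applies to $\tilde X\supset X$. Consider the exact sequence
\begin{equation}\label{eq:conormal}
0\to\mathcal C\to\tilde\cP|_X\to\cP\to0 .
\end{equation}

\begin{lema}\label{lem:conormal}
The bundle $\mathcal C$ is filtered by positive bundles.
\end{lema}
\begin{proof}
Its weights have the form $\lambda-\beta$, with $\beta$ a short positive root. Let $\alpha$ be marked. Only one preimage of $\alpha$ is marked, so the weight $\lambda-\alpha$ has multiplicity one in both tangent spaces. Thus $\beta\neq\alpha$, and since $\beta$ is short, $\pr\beta\alpha\leq1\leq\pr\lambda\alpha$.
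\end{proof}

We need two more known results.

\begin{fact}\label{fact:brion}
The subvariety $G/B\subset\tilde G/\tilde B$ has a flat degeneration, through $\tilde G$-translates, to a reduced union of Schubert varieties.
\end{fact}

Indeed, the four pairs above are spherical of minimal rank, so $G/B$ is multiplicity-free \cite[Theorem A and Section 2.1]{Res}. The degeneration is then given by \cite[Lemma 1, Theorem 1 and Section 4]{Bri}.

\begin{fact}\label{fact:mathieu}
Let $\cS(Z)$ be a Schubert bundle on $\tilde X$ with $Z$ irreducible, let $\tilde\mu$ be dominant, and let $W\subset\tilde G/\tilde B$ be a union of Schubert varieties. Then $\cS(Z)\otimes\cL_{\tilde\mu}$ has no higher cohomology on $W$, and all its sections on $W$ extend to $\tilde G/\tilde B$.
\end{fact}

By Mathieu's theorem \cite{Mat}, this bundle is filtered by bundles whose fibers are dual Demazure modules. The cohomology of such a bundle on $W$ is that of a globally generated line bundle on a larger union of Schubert varieties \cite{Polo}, so Fact \ref{fact:nef} applies. See \cite{vdK} for an account of both results.

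By Fact \ref{fact:brion} and semicontinuity, Fact \ref{fact:mathieu} also holds for $W=G/B$. The same is true of Lemma \ref{lem:chain}(b) for $\tilde X$. There, each graded piece of the augmented bar complex has terms of constant dimension in the family, and exactness is an open condition.

\begin{lema}\label{lem:restrict}
Let $\cS=\cS(\nu,J)$ be one of the bundles on $\tilde X$ given by Proposition \ref{prop:good}. Then $\cS|_X\otimes E_\mu$ has no higher cohomology for every dominant weight $\mu$ of $G$. Moreover $H^0(\tilde X,\cS)\to H^0(X,\cS)$ is surjective.
\end{lema}
\begin{proof}
For $\alpha\in J$, let $K_\alpha$ be the kernel of $\cS(\nu,\{\alpha\})\to\tilde E_\nu$. We have an exact sequence
$$0\to\bigoplus_{\alpha\in J}K_\alpha\to\cS\to\tilde E_\nu\to0 .$$
Fact \ref{fact:mathieu} applies to $\cS(\nu,\{\alpha\})$ and to $\tilde E_\nu$. By Lemma \ref{lem:mult}, the sections of $\tilde E_\nu\otimes\cL_{\tilde\mu}$ on $G/B$ come from $\tilde V_\nu^*\otimes\tilde V_{\tilde\mu}^*$, so they lift to $\cS(\nu,\{\alpha\})\otimes\cL_{\tilde\mu}$. Hence $K_\alpha|_X\otimes E_\mu$ has no higher cohomology, which gives the first assertion.

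For $\mu=0$, we see that $\tilde V_\nu^*\to H^0(X,\tilde E_\nu)$ is surjective, and that its kernel $N$ surjects onto each $H^0(X,K_\alpha)$. We must show that $N$ surjects onto their direct sum. By the K\"unneth formula we may treat each simple factor separately, and there is nothing to prove for the factors that were not enlarged. It then suffices to show that the $G$-modules $H^0(X,K_\alpha)$, for $\alpha\in J$, have no common constituents.

The weights of $K_\alpha$ are obtained from $\nu-s\alpha$, with $s\geq1$, by subtracting unmarked simple roots. Suppose that $\alpha$ restricts to a long root $\bar\alpha$. Then $\alpha$ is the only preimage of $\bar\alpha$. The coefficient of $\bar\alpha$ therefore distinguishes the restricted weights of $K_\alpha$ from those of every other $K_{\alpha'}$.

Suppose that $\alpha,\alpha'\in J$ both restrict to short roots, with $\alpha$ the farther from the multiple bond. Consider the subdiagram formed by $\alpha$ and the unmarked roots. As $\alpha'$ is marked, the component of $\alpha$ in this subdiagram is the same for $G$ and for $\tilde G$. Thus $X$ is a union of fibers of the projection of $\tilde X$ that forgets the marking at $\alpha$. Such a fiber is a minimal orbit of a Levi subgroup. On it, $\cS(\nu,\{\alpha\})$ and $\tilde E_\nu$ are Schubert bundles with the same highest weight, so they have the same sections by Lemma \ref{lem:mult}. Hence $H^0(X,K_\alpha)=0$. So at most one root with short restriction contributes, and the lemma follows.
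\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tangent}]
Let $\cS$ and $\mu$ be as in Lemma \ref{lem:restrict}. Let $\bF$ be the tensor product over $\tilde A$ of the minimal $\tilde A$-resolution of $\Gamma(\cS)$ and the minimal $A$-resolution of $\Gamma(E_\mu)$. Both modules are linear, so $\bF_i$ is a free $A$-module generated in degree $i$. The homology of $\bF$ is $\Tor^{\tilde A}(\Gamma(\cS),\Gamma(E_\mu))$.

Apply Lemma \ref{lem:chain}(b) with $W=G/B$, together with Lemmas \ref{lem:diagonal} and \ref{lem:restrict}. We find that $\cS|_X\otimes E_\mu$ is linear on $X$. Taking $\mu=0$, we also find that
$$\Tor^{\tilde A}(\Gamma(\cS),\C)\longrightarrow\Tor^A(\Gamma(\cS|_X),\C)$$
is surjective. By Proposition \ref{prop:good} and Lemma \ref{lem:ses}, both statements remain true with $S^j\tilde\cP$ in place of $\cS$.

The sequence \eqref{eq:conormal} gives a finite resolution
$$\cdots\to\textstyle\bigwedge^2\mathcal C\otimes S^{j-2}\tilde\cP|_X\to\mathcal C\otimes S^{j-1}\tilde\cP|_X\to S^j\tilde\cP|_X\to S^j\cP\to0 .$$
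By Lemma \ref{lem:conormal}, all the terms to the left of $S^j\cP$ are linear. Repeated use of Lemma \ref{lem:ses} shows that $S^j\cP$ is linear, and that the last arrow is surjective on $\Tor^A(\Gamma(-),\C)$. Hence the algebra homomorphism $\Tor^{\tilde A}(\tilde\cT,\C)\to\Tor^A(\cT,\C)$ is surjective. Its source is generated by the part with $j=1$, by Section 3, and therefore so is its target.
\end{proof}

\end{document}
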